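# Non-solvable base change for Hilbert modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F'/F$ be any extension of totally real number fields. We prove that every regular algebraic cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_F)$ has a base change to $F'$. For general $F'$ this was known only when $F=\mathbb Q$. The proof propagates base change along congruences. The new ingredient is that Hilbert modular forms with prescribed supercuspidal types are connected by congruences that preserve those types.

## 1. Introduction

By a *Hilbert form* over a totally real field $F$ we mean a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_F)$. Up to twist, these are the Hilbert newforms whose weights are all at least 2 and of the same parity. The level and character are arbitrary.

Langlands functoriality predicts that a Hilbert form has a base change to every finite extension $F'/F$. For forms without complex multiplication (CM), the known cases are the following.

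* Towers of cyclic extensions (Saito, Shintani, Langlands [La]) and non-normal cubic extensions [JPSS].
* $F=\mathbb Q$ and $F'$ totally real. After work of Hida and Maeda [HM], this was proved by Dieulefait [D1, D2]. Clozel, Newton and Thorne [CNT] gave a second proof, which also treats symmetric powers.

See [BDH, §1] for a recent account. Potential automorphy [BLGGT] gives base change only to some unspecified extension of $F'$. Dieulefait and Pacetti [DP] proposed to treat general $F$ through connectedness of Hecke algebras. They linked any two Hilbert forms by congruences, but could not ensure that modularity lifting theorems apply to the links.

We settle the problem for all extensions of totally real fields.

**Theorem A.** *Let $F'/F$ be a finite extension of totally real fields, not necessarily Galois or solvable. Let $\pi$ be a Hilbert form over $F$. There is a Hilbert form $\Pi$ over $F'$ such that, for every place $w$ of $F'$ above a place $v$ of $F$, the Langlands parameter of $\Pi_w$ is the restriction of that of $\pi_v$.*

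**Corollary B.**

1. *A Hilbert form over $F$ has a base change to every CM field containing $F$.*
2. *If $\pi$ is a Hilbert form without CM, every $\mathrm{Sym}^n\pi$ has a cuspidal base change to every totally real extension of $F$.*
3. *An elliptic curve $E$ over any totally real field is modular if $\mathbb Q(j(E))$ has degree at most $3$, or has degree $4$ and does not contain $\sqrt5$.*

Theorem A concerns lifting only. We prove nothing about non-solvable descent.

### Method

We start from the method that Arias-de-Reyna, Dieulefait and Pérez [ADP] use for $\mathrm{GL}_2\otimes\mathrm{GL}_n$, which builds on [D1, D2]. One links the given form to a *seed*, for which functoriality is known, by a *safe chain*: a chain of congruences to each of which a lifting theorem applies. Residual images are kept large by an auxiliary supercuspidal place, the "good dihedral prime" of Khare and Wintenberger [KW].

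The chain in [ADP] is explicit. It removes the good dihedral prime and ends with computations in specific spaces of classical modular forms, which have no counterpart over a general $F$.

We keep the supercuspidal places and show that a chain exists without constructing it. Section 3 proves connectedness for forms with fixed supercuspidal types. This is in the spirit of Mazur's theorem [Ma, II.10.6] and of [DP], but fixing the types gives control over every link. Section 4 shows that two suitable types force large residual image in *every* characteristic. Supercuspidal types above 2 then make Kisin's 2-adic lifting theorem applicable, so every congruence is safe.

The proof does not use the case $F=\mathbb Q$ or any machine computation.

## 2. Notation and quoted results

We write $G_F$ for the absolute Galois group. For a finite place $v$, we write $G_v\supset I_v$ for its decomposition and inertia groups and $Nv$ for its norm. The $\ell$-adic cyclotomic character is $\varepsilon$, with Hodge–Tate weight $1$.

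Let $\pi$ be a Hilbert form and $\iota:\overline{\mathbb Q}_\ell\simeq\mathbb C$. There is an irreducible, totally odd representation $\rho_{\pi,\iota}:G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_\ell)$ with
$$\iota\,\mathrm{WD}(\rho_{\pi,\iota}|_{G_v})^{F\text{-ss}}\simeq \mathrm{rec}(\pi_v^\vee\otimes|\det|^{1/2})$$
at every finite place $v$. It is de Rham above $\ell$, with distinct Hodge–Tate weights, and these weights determine $\pi_\infty$. This is due to Carayol, Taylor, Blasius–Rogawski, Saito, Kisin and Skinner; see [Sk]. Such representations are called *modular*. We write $\bar\rho_{\pi,\iota}$ for the semisimplified reduction.

Let $F'/F$ be totally real. We say that $\pi$ *lifts to $F'$* if $\rho_{\pi,\iota}|_{G_{F'}}$ is modular. By Chebotarev's theorem, this does not depend on $\ell$ or $\iota$. By the compatibilities above, it is equivalent to the conclusion of Theorem A.

Let $\mathcal H(F)$ be the set of Hilbert forms of parallel weight 2 and trivial central character. Equivalently, $\rho_{\pi,\iota}$ has determinant $\varepsilon$ and Hodge–Tate weights $\{0,1\}$. For such $\pi$ and an unramified place $v\nmid\ell$, arithmetic Frobenius has characteristic polynomial $X^2-\iota^{-1}(a_v(\pi))X+Nv$. Here $a_v(\pi)$ is the eigenvalue of $T_v$. The $a_v(\pi)$ are integers of a number field.

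The *inertial type* at $v$ is the restriction of the Weil–Deligne representation to $I_v$, together with its monodromy operator. We call $\pi$ *Steinberg at $v$* if $\pi_v$ is an unramified twist of the Steinberg representation.

A *dihedral character at $v$* is a character $\theta:I_v\to\mathbb C^\times$ whose order is an odd prime dividing $Nv+1$. It is tame, and Frobenius conjugates it to $\theta^{-1}\ne\theta$. We say that $\pi$ has *type $\theta$ at $v$* if its inertial type is $\theta\oplus\theta^{-1}$. Its Weil–Deligne representation is then irreducible, so $\pi_v$ is supercuspidal.

Call $\bar\rho:G_F\to\mathrm{GL}_2(\overline{\mathbb F}_\ell)$ *big* if its projective image contains a conjugate of $\mathrm{PSL}_2(k)$ for a finite field $k\subset\overline{\mathbb F}_\ell$ with $|k|\ge7$. Call it *$d$-big* if $k$ can also be chosen with $|\mathrm{PSL}_2(k)|>d$.

**Lemma 2.1.** *A big representation stays big over any solvable Galois extension. A $d$-big representation stays big over any extension whose Galois closure has degree at most $d$.*

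*Proof.* We may assume that the extension is Galois. The new projective image is normal in the old one, with solvable quotient in the first case and index at most $d$ in the second. So it meets the non-abelian simple group $\mathrm{PSL}_2(k)$ in a nontrivial normal subgroup, and hence contains it. ∎

In particular, a big representation is big on $G_{F(\zeta_\ell)}$. It therefore satisfies the image hypotheses of the lifting theorems below, including the special ones for $\ell=2$ and $\ell=5$.

We use the following published results, stated only in the generality we need. All number fields in them are totally real. All Galois representations are continuous and unramified almost everywhere.

**(Q1) Large image** [Dim, Prop. 0.1]. If $\pi$ has no CM, then for all large $\ell$ and all $\iota$ the image of $\bar\rho_{\pi,\iota}$ contains a conjugate of $\mathrm{SL}_2(\mathbb F_\ell)$.

**(Q2) Solvable base change and descent** ([La]; [BLGGT, Lemma 2.2.2]). Let $L/F$ be solvable Galois. Let $\rho:G_F\to \mathrm{GL}_2(\overline{\mathbb Q}_\ell)$ be totally odd, with $\rho|_{G_L}$ irreducible. Then $\rho$ is modular if and only if $\rho|_{G_L}$ is.

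**(Q3) Weight two, $\ell$ odd** ([BD, Thm. 3.2.2], building on work of Kisin, Gee and Barnet-Lamb–Gee–Geraghty). Let $\ell$ be odd. Let $\bar\rho$ be big, of determinant $\bar\varepsilon$, and the reduction of a modular representation.

* (a) Every lift of $\bar\rho$ that has determinant $\varepsilon$, and is de Rham with weights $\{0,1\}$ above $\ell$, is modular.
* (b) Let $S$ be a finite set of finite places containing those above $\ell$ and those where $\bar\rho$ ramifies. For $v\in S$, let $\rho_v$ be a lift of $\bar\rho|_{G_v}$ with determinant $\varepsilon$, de Rham with weights $\{0,1\}$ if $v\mid\ell$. Then there is $\pi'\in\mathcal H(F)$ with $\bar\rho_{\pi',\iota}\simeq\bar\rho$ that is unramified outside $S$ and has the inertial type of $\rho_v$ at each $v\in S$.

**(Q4) Weight two, $\ell=2$** [Ki, Thms. 0.9 and 3.3.5]. Let $\rho:G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_2)$ have determinant $\varepsilon$. Suppose that $\bar\rho\simeq\bar\rho_{\pi,\iota}$ with $\pi\in\mathcal H(F)$, and that $\bar\rho$ has non-solvable image. Suppose that at every $v\mid2$, both $\rho$ and $\rho_{\pi,\iota}$ are potentially Barsotti–Tate and not potentially ordinary. Then $\rho$ is modular.

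**(Q5) Change of weight** [BLGGT, Thm. 4.2.1 and Lemma 2.2.2]. Let $\ell\geq7$. Let $\rho$ be totally odd with distinct Hodge–Tate weights, and suppose that $\bar\rho\simeq\bar\rho_{\pi,\iota}$ is big. If $\rho$ and $\rho_{\pi,\iota}$ are potentially diagonalizable above $\ell$, then $\rho$ is modular.

Potential diagonalizability is preserved by restriction to finite extensions. It holds for crystalline representations of an unramified extension of $\mathbb Q_\ell$ whose weights differ by at most $\ell-2$ [BLGGT, Lemma 1.4.3]. It also holds for two-dimensional potentially Barsotti–Tate representations [GK, Lemma 4.4.1].

**(Q6) Elliptic curves** [FLS, Thm. 3]. An elliptic curve $E/F$ is modular if $G_{F(\zeta_3)}$ acts absolutely irreducibly on $E[3]$.

**(Q7) Prescribed completions** [CHT, Lemma 4.1.2]. Given finite Galois extensions of $F_v$ for finitely many finite places $v$, there is a totally real solvable Galois extension of $F$ with these completions.

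## 3. Connectedness with fixed types

Let $R$ be a nonempty finite set of finite places of $F$ with $|R|+[F:\mathbb Q]$ even. Fix a dihedral character $\theta_v$ at each $v\in R$. Let $W$ be a nonempty finite set of finite places, disjoint from $R$, whose classes generate the narrow class group of $F$. Put
$$\mathcal A=\{\pi\in\mathcal H(F):\ \pi\text{ has type }\theta_v\text{ at each }v\in R,\text{ and is unramified outside }R\cup W\}.$$
There is no condition at the places of $W$.

**Theorem 3.1.** *Suppose that $\mathcal A=\mathcal A_1\sqcup\mathcal A_2$ with both parts nonempty. Then there are $\pi_1\in\mathcal A_1$, $\pi_2\in\mathcal A_2$, a prime $\ell$ and $\iota:\overline{\mathbb Q}_\ell\simeq\mathbb C$ such that $\bar\rho_{\pi_1,\iota}\simeq\bar\rho_{\pi_2,\iota}$.*

*Proof.* **Step 1: the space of forms.** Let $D/F$ be the quaternion algebra ramified exactly at $R$ and the infinite places. Fix a maximal order $\mathcal O_D$. Let $G$ be the algebraic group $D^\times/\mathbb G_m$, and let $\mathbb A_f$ be the finite adeles of $F$. Put $H=\prod_{w\in W}G(F_w)$, and let $K\subset G(\mathbb A_f)$ be the image of $\prod_{v\notin W}\mathcal O_{D,v}^\times$.

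For $v\in R$, the residue field of $\mathcal O_{D,v}$ is the quadratic extension $k_v'$ of the residue field $k_v$ of $F_v$. By local class field theory, $\theta_v$ is a character of $k_v'^\times/k_v^\times$. The product of the $\theta_v$ is thus a character $\theta$ of $K$.

Let $V$ be the space of locally constant functions $f:G(F)\backslash G(\mathbb A_f)\to\mathbb C$ such that $f(gk)=\theta(k)f(g)$ for all $k\in K$. The quotient $G(F)\backslash G(\mathbb A_f)$ is compact, and we give $V$ the $L^2$ inner product. The group $H$ acts by right translation. The operators $T_v$ for $v\notin R\cup W$ commute with $H$ and with each other. They are self-adjoint, since their double cosets in $\mathrm{PGL}_2(F_v)$ are stable under inversion.

No one-dimensional automorphic representation contributes to $V$. Indeed, its local components have order at most 2, whereas $\theta_v$ has odd order greater than 1. For $v\in R$, an irreducible representation of $G(F_v)$ contains $\theta_v$ exactly when its Jacquet–Langlands transfer has type $\theta_v$ [BH, §§34, 54, 56]. The global Jacquet–Langlands correspondence and strong multiplicity one therefore give
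$$V=\bigoplus_{\pi\in\mathcal A}V_\pi,$$
where $V_\pi\neq0$ is the eigenspace on which each $T_v$ acts by $a_v(\pi)$.

Let $e$ be the projector onto $\bigoplus_{\pi\in\mathcal A_1}V_\pi$ along the other summands. It commutes with $H$. Assume that there is no congruence as in the theorem. We will show that $e=0$ or $e=1$, a contradiction.

**Step 2: an integral orthogonal basis.** Let $U\subset H$ be a torsion-free compact open subgroup. Such subgroups form a basis of neighbourhoods of $1$, so $V$ is the union of the finite-dimensional spaces $V^U$.

For $x\in G(\mathbb A_f)$, the group $G(F)\cap xUKx^{-1}$ is finite and embeds in a conjugate of $U$. So it is trivial. Hence there is a unique $\delta_{x,U}\in V^U$ supported on $G(F)xUK$ with $\delta_{x,U}(x)=1$. Changing $x$ within its double coset multiplies $\delta_{x,U}$ by a root of unity.

Choosing one $x$ in each double coset gives an orthogonal basis of $V^U$. In this basis, the entries of each $T_v$ are sums of values of $\theta$.

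**Step 3: $e$ is integral.** Only finitely many $\pi$ have $V_\pi^U\ne0$. Let $\mathcal O\subset\mathbb C$ be the ring of integers of a number field containing their Hecke eigenvalues and the values of $\theta$. Let $\mathbb T\subset\mathrm{End}(V^U)$ be the $\mathcal O$-algebra generated by the $T_v$. Each of these $\pi$ gives a surjection $\mathbb T\to\mathcal O$, with kernel $\mathfrak p_\pi$.

Suppose that $\mathfrak p_{\pi_1}+\mathfrak p_{\pi_2}$ lies in a maximal ideal $\mathfrak m$, with $\pi_i\in\mathcal A_i$. Then $\lambda=\mathfrak m\cap\mathcal O$ is maximal, and
$$a_v(\pi_1)\equiv a_v(\pi_2)\pmod\lambda\qquad(v\notin R\cup W).$$
Choose $\iota$ inducing $\lambda$. By the Chebotarev and Brauer–Nesbitt theorems, $\bar\rho_{\pi_1,\iota}\simeq\bar\rho_{\pi_2,\iota}$, contrary to our assumption.

So the ideals $J_i=\bigcap_{\pi\in\mathcal A_i,\,V_\pi^U\neq 0}\mathfrak p_\pi$ satisfy $J_1+J_2=\mathbb T$. Write $1=j_1+j_2$ with $j_i\in J_i$. Then $e|_{V^U}=j_2\in\mathbb T$. In particular, its matrix $(e_{xy})$ has entries in $\mathcal O$.

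**Step 4: $e$ is diagonal.** An idempotent polynomial in commuting self-adjoint operators is an orthogonal projector. Hence
$$e_{xx}=\frac{\|e\,\delta_{x,U}\|^2}{\|\delta_{x,U}\|^2}\in[0,1].\tag{1}$$

Let $\sigma\in\mathrm{Aut}(\mathbb C)$. Applying $\sigma$ to the matrix of $T_v$ gives the matrix of $T_v$ on the space defined by $\sigma\circ\theta$, in the corresponding orthogonal basis. So $(\sigma e_{xy})$ is again an idempotent polynomial in commuting self-adjoint operators, and $\sigma(e_{xx})\in[0,1]$.

Thus $e_{xx}$ is an algebraic integer with all its conjugates in $[0,1]$. If it is nonzero, its norm is a positive integer, which forces $e_{xx}=1$. By (1),
$$e\,\delta_{x,U}=\eta(x,U)\,\delta_{x,U}\qquad\text{with }\eta(x,U)\in\{0,1\}.$$
(This step is a form of the classical Eichler–Kneser uniqueness of orthogonal decompositions of definite lattices.)

**Step 5: $e$ is scalar.** If $U'\subset U$ is an open subgroup, then $\delta_{x,U}=\sum_{u\in U/U'}\delta_{xu,U'}$, and the terms have disjoint supports. So $\eta(x,U')=\eta(x,U)$. Hence $\eta(x)=\eta(x,U)$ is independent of $U$.

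The function $\eta$ is left $G(F)$-invariant and right $K$-invariant. For $h\in H$ we have $h\cdot\delta_{x,U}=\delta_{xh^{-1},\,hUh^{-1}}$. Since $e$ commutes with $h$, the function $\eta$ is also right $H$-invariant.

The algebra $D$ is split at the places of $W$. By strong approximation for its norm-one group, the reduced norm identifies
$$D^\times\backslash (D\otimes_F\mathbb A_f)^\times\Big/\prod_{w\in W}D_w^\times\prod_{v\notin W}\mathcal O_{D,v}^\times$$
with the narrow class group modulo the classes of $W$. This group is trivial, so $G(\mathbb A_f)=G(F)HK$.

Therefore $\eta$ is constant. The $\delta_{x,U}$ span $V$, so $e=0$ or $e=1$. ∎

## 4. Big image in every characteristic

Fix an integer $d\ge1$. For a finite set $\Sigma$ of rational primes containing 2, let $F_\Sigma$ be the compositum of the quadratic extensions of $F$ that are unramified at all finite places not above $\Sigma$. It is a finite abelian extension of $F$.

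An *auxiliary triple for $\Sigma$* is a triple $(t,\mathfrak q,\theta)$ in which:

* $t\notin\Sigma$ is a prime with $t>\max(d,5)$;
* $\mathfrak q$ is a finite place of $F$, not above $\Sigma\cup\{t\}$, that splits completely in $F_\Sigma$ and satisfies $t\mid N\mathfrak q+1$;
* $\theta$ is a dihedral character at $\mathfrak q$ of order $t$.

Let $\Sigma_1$ contain $2,3,5$ and the primes ramified in $F$. Let $(t_1,\mathfrak q_1,\theta_1)$ be an auxiliary triple for $\Sigma_1$. Put $\Sigma_2=\Sigma_1\cup\{t_1,p_1\}$, where $p_1$ is the residue characteristic of $\mathfrak q_1$. Let $(t_2,\mathfrak q_2,\theta_2)$ be an auxiliary triple for $\Sigma_2$.

**Proposition 4.1.** *Suppose that $\pi\in\mathcal H(F)$ has type $\theta_i$ at $\mathfrak q_i$ for $i=1,2$, and is unramified at all other finite places not above $\Sigma_1$. Then $\bar\rho=\bar\rho_{\pi,\iota}$ is $d$-big for every prime $\ell$ and every $\iota$.*

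*Proof.* Put $i=2$ if $\ell\in\Sigma_2$, and $i=1$ otherwise. Then $\ell\neq t_i$ and $\mathfrak q_i\nmid\ell$. So $\bar\rho|_{I_{\mathfrak q_i}}$ is the sum of two distinct, mutually inverse characters of order $t_i$, which Frobenius interchanges. Hence $\bar\rho|_{G_{\mathfrak q_i}}$ is irreducible, and the projective image of $\bar\rho$ has an element of prime order $t_i\geq7$.

By Dickson's classification, this projective image is either dihedral or conjugate to some $\mathrm{PSL}_2(k)$ or $\mathrm{PGL}_2(k)$. In the latter case $t_i$ divides $|\mathrm{PSL}_2(k)|$. Then $|k|\ge7$ and $|\mathrm{PSL}_2(k)|>d$, as required.

It remains to exclude the case where $\bar\rho$ is induced from a quadratic extension $M/F$. Such an $M$ is unramified wherever $\bar\rho$ is. It is also unramified at $\mathfrak q_i$, because $\bar\rho(I_{\mathfrak q_i})$ has odd order. We will show that $\mathfrak q_i$ splits in $M$. This contradicts the irreducibility of $\bar\rho|_{G_{\mathfrak q_i}}$.

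**Case 1: $\ell\in\Sigma_2$.** Here $M$ is unramified at all finite places not above $\Sigma_2$. So $M\subset F_{\Sigma_2}$, and $\mathfrak q_2$ splits in $M$.

**Case 2: $\ell\notin\Sigma_2$.** Here $\ell\geq7$ and $\ell$ is unramified in $F$.

We first show that $M$ is unramified at each $v\mid\ell$ with $v\ne\mathfrak q_2$. At such a place $\rho_{\pi,\iota}$ is Barsotti–Tate. Write $(\bar\rho|_{I_v})^{\rm ss}=\chi_1\oplus\chi_2$. By Raynaud's theorem [Ra, §3.4], there is a fundamental character $\omega$ of some level $m$, of order $\ell^m-1$, such that
$$\chi_1=\omega^{\sum_{j=0}^{m-1}a_j\ell^j}\quad(a_j\in\{0,1\}),\qquad \chi_1\chi_2=\bar\varepsilon=\omega^{\sum_{j=0}^{m-1}\ell^j}.$$
Thus $(\chi_1/\chi_2)^2=\omega^s$ with $s=2\sum_j(2a_j-1)\ell^j$. We have $s\equiv\pm2\pmod\ell$, so $s\neq0$. Also
$$|s|\le\frac{2(\ell^m-1)}{\ell-1}<\ell^m-1.$$
Hence $(\chi_1/\chi_2)^2\ne1$.

On the other hand, $\bar\rho$ has trace zero outside $G_M$. If $M$ were ramified at $v$, then $\chi_1/\chi_2$ would equal $-1$ on $I_v\smallsetminus G_M$. This set generates $I_v$, so $(\chi_1/\chi_2)^2=1$, a contradiction.

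So the only finite places that can ramify in $M$ are $\mathfrak q_2$ and those above $\Sigma_1$. We finish by reciprocity. Let $\varpi$ be the idele that is a uniformizer at $\mathfrak q_1$ and $1$ elsewhere. Since $\mathfrak q_1$ splits in $F_{\Sigma_1}$, class field theory gives
$$\varpi=a\,y^2u,\qquad a\in F^\times,\ y\in\mathbb A_F^\times,$$
where the idele $u$ is $1$ at the infinite places and the places above $\Sigma_1$, and is a unit elsewhere.

The element $a$ has even valuation at every finite place not above $\Sigma_2$. So $F(\sqrt a)\subset F_{\Sigma_2}$, and $a$ is a square in $F_{\mathfrak q_2}$. Hence $u_{\mathfrak q_2}$ is a square too. If $\chi$ is the quadratic idele class character of $M/F$, then
$$\chi(\varpi)=\chi(u)=\chi_{\mathfrak q_2}(u_{\mathfrak q_2})=1.$$
So $\mathfrak q_1$ splits in $M$. ∎

## 5. Safe congruences

In this section $F'/F$ is a fixed totally real extension, and $d$ is the degree of its Galois closure over $F$.

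**Lemma 5.1.** *Let $\pi,\pi'\in\mathcal H(F)$, and suppose that $\bar\rho_{\pi,\iota}\simeq\bar\rho_{\pi',\iota}$ is $d$-big. If $\ell=2$, suppose also that both forms are supercuspidal at every $v\mid2$. Then $\pi$ lifts to $F'$ if and only if $\pi'$ does.*

*Proof.* The common residual representation is big on $G_{F'}$ by Lemma 2.1. If $\ell$ is odd, apply (Q3)(a) over $F'$.

Let $\ell=2$, let $v\mid2$, and let $\rho$ be the representation attached to either form. Its Weil–Deligne representation at $v$ is irreducible. So $\rho|_{G_v}$ is potentially crystalline with weights $\{0,1\}$, that is, potentially Barsotti–Tate.

If $\rho|_{G_v}$ were potentially ordinary, it would have a unique line on which an open subgroup of $I_v$ acts by $\varepsilon$. By uniqueness this line would be $G_v$-stable, and the Weil–Deligne representation would be reducible. So $\rho|_{G_v}$ is not potentially ordinary.

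Both properties persist over finite extensions of $F_v$. Hence (Q4) applies over $F'$. ∎

The next lemma is a standard change of type, as in [KW].

**Lemma 5.2.** *Let $\pi\in\mathcal H(F)$, let $\ell$ be odd, and suppose that $\bar\rho=\bar\rho_{\pi,\iota}$ is $d$-big. Let $\theta$ be a dihedral character of order $\ell$ at a place $v$. Suppose either that $\pi$ is Steinberg at $v$, or that $\pi$ is unramified at $v$ and $\mathrm{tr}\,\bar\rho(\mathrm{Frob}_v)=0$.*

*Then there is $\pi'\in\mathcal H(F)$ with type $\theta$ at $v$, and with the same inertial type as $\pi$ at every other finite place, such that $\pi'$ lifts to $F'$ if and only if $\pi$ does.*

*Proof.* We have $Nv\equiv-1\pmod\ell$. In both cases, $\bar\rho|_{G_v}$ factors through the tame quotient $\mathbb Z_\ell\rtimes\widehat{\mathbb Z}$. This has generators $\tau,\phi$ with $\phi\tau\phi^{-1}=\tau^{Nv}$. In a suitable basis,
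$$\bar\rho(\phi)=\begin{pmatrix}\alpha&0\\0&-\alpha\end{pmatrix},\qquad\bar\rho(\tau)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad\alpha=\pm1 .$$

Put $\zeta=\iota^{-1}\theta(\tau)$ and $c=(\zeta+\zeta^{-1})/2$. Choose a lift $\tilde\alpha\in\overline{\mathbb Z}_\ell$ of $\alpha$ with $\tilde\alpha^2=-Nv$. If $b\neq0$, let $x$ be a lift of $b$ and put $y=(c^2-1)/x$. If $b=0$, put $x=y=(\zeta-\zeta^{-1})/2$. Define
$$\rho_v(\phi)=\begin{pmatrix}\tilde\alpha&0\\0&-\tilde\alpha\end{pmatrix},\qquad\rho_v(\tau)=\begin{pmatrix}c&x\\y&c\end{pmatrix}.$$
The second matrix has eigenvalues $\zeta^{\pm1}$, so it has order $\ell$. The first matrix conjugates it to its inverse, which is its $Nv$-th power. Thus $\rho_v$ is a lift of $\bar\rho|_{G_v}$ with determinant $\varepsilon$ and type $\theta$.

Apply (Q3)(b), using $\rho_v$ at $v$ and $\rho_{\pi,\iota}|_{G_w}$ at every other place $w$ that divides $\ell$ or the level of $\pi$. This gives $\pi'$. The last assertion follows from Lemma 5.1. ∎

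**Lemma 5.3.** *Let $\pi,\pi'\in\mathcal H(F)$ have no CM. Let $\Sigma\ni2$ be a finite set of primes outside which $F$, $\pi$ and $\pi'$ are unramified. Then there are an auxiliary triple $(t,\mathfrak q,\theta)$ for $\Sigma$ and an isomorphism $\iota:\overline{\mathbb Q}_t\simeq\mathbb C$ such that $\bar\rho_{\pi,\iota}$ and $\bar\rho_{\pi',\iota}$ are $d$-big and have trace zero at $\mathrm{Frob}_{\mathfrak q}$.*

*Proof.* Choose a prime $t\notin\Sigma$, with $t>\max(d,5)$, that splits completely in both Hecke fields and is large enough for (Q1) to apply to both forms. Choose any $\iota$. Both residual representations are defined over $\mathbb F_t$ and have determinant $\bar\varepsilon$. So both map $G_{F(\zeta_t)}$ onto $\mathrm{SL}_2(\mathbb F_t)$, and both are $d$-big.

Let $A/F$ be the extension cut out by $\bar\varepsilon$ and the two projective representations. By Goursat's lemma, $\mathrm{Gal}(A/F(\zeta_t))$ is isomorphic to $\mathrm{PSL}_2(\mathbb F_t)$ or its square, so it is perfect. Hence the abelian extension $A\cap F_\Sigma$ of $F$ lies in $F(\zeta_t)$. Above $t$, the extension $F(\zeta_t)/F$ is totally ramified and $F_\Sigma/F$ is unramified. So $A\cap F_\Sigma=F$.

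By Chebotarev's theorem, there is a place $\mathfrak q$, not above $\Sigma\cup\{t\}$, whose Frobenius is trivial on $F_\Sigma$ and is a complex conjugation on $A$. Then $N\mathfrak q\equiv-1\pmod t$ and both traces vanish. Take for $\theta$ any character of $I_{\mathfrak q}$ of order $t$. ∎

**Proposition 5.4.** *Suppose that $[F:\mathbb Q]+\#\{v\mid2\}$ is even. Let $\pi,\pi'\in\mathcal H(F)$ be Steinberg at every place above $2$. Then $\pi$ lifts to $F'$ if and only if $\pi'$ does.*

*Proof.* For each $v\mid2$, choose a prime $t_v$ dividing the odd number $Nv+1$, and a dihedral character $\theta_v$ at $v$ of order $t_v$.

Choose a finite set of primes $\Sigma_1$ that contains $2,3,5$, all the $t_v$, and all primes above which $F$, $\pi$ or $\pi'$ ramifies. Take it large enough that the set $W$ of places above $\Sigma_1\smallsetminus\{2\}$ generates the narrow class group.

We now modify both forms several times by Lemma 5.2. No modification changes whether a form lifts to $F'$.

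1. A form with a Steinberg place has no CM. So Lemma 5.3 gives an auxiliary triple $(t_1,\mathfrak q_1,\theta_1)$ for $\Sigma_1$. By Lemma 5.2 with $\ell=t_1$, we may assume that both forms have type $\theta_1$ at $\mathfrak q_1$.
2. Both forms are still Steinberg above 2. Define $\Sigma_2$ as in Section 4. Lemma 5.3 gives an auxiliary triple $(t_2,\mathfrak q_2,\theta_2)$ for $\Sigma_2$. By Lemma 5.2 with $\ell=t_2$, we may assume that both forms also have type $\theta_2$ at $\mathfrak q_2$.
3. Proposition 4.1 now applies to both forms, and continues to apply if their types above 2 are changed. For each $v\mid2$ in turn, apply Lemma 5.2 with $\ell=t_v$. We may then assume that both forms have type $\theta_v$ at every $v\mid 2$.

Put $R=\{v\mid2\}\cup\{\mathfrak q_1,\mathfrak q_2\}$, so that $|R|+[F:\mathbb Q]$ is even. Both forms now lie in the set $\mathcal A$ of Section 3 defined by $R$, $W$ and these characters.

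Let $\mathcal A_1$ consist of the members of $\mathcal A$ that lift to $F'$, and let $\mathcal A_2$ be its complement. Every member of $\mathcal A$ is supercuspidal above 2. By Proposition 4.1, all its residual representations are $d$-big. So Lemma 5.1 rules out a congruence between $\mathcal A_1$ and $\mathcal A_2$ in any characteristic. By Theorem 3.1, one of the two sets is empty. ∎

## 6. Proof of Theorem A

We first provide a seed.

**Lemma 6.1.** *Over every totally real field $L$ there is $\pi_0\in\mathcal H(L)$ that is Steinberg at all places above $2$ and lifts to every totally real extension of $L$.*

*Proof.* The curve $E:y^2+xy=x^3+2$ has $c_4=1$ and discriminant $-2\cdot5\cdot173$. So it has multiplicative reduction at 2, and inertia at 2 acts on $E[3]$ through a group of order 3.

A direct count gives $\#E(\mathbb F_7)=8$. So $\mathrm{Frob}_7$ acts on $E[3]$ with the irreducible characteristic polynomial $X^2+1$. An irreducible subgroup of $\mathrm{GL}_2(\mathbb F_3)$ of order divisible by 3 contains $\mathrm{SL}_2(\mathbb F_3)$. The determinant is surjective, so $G_{\mathbb Q}$ has image $\mathrm{GL}_2(\mathbb F_3)$.

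If $L$ is totally real, $G_L$ contains every complex conjugation of $G_{\mathbb Q}$. The images of these generate a normal subgroup of $\mathrm{GL}_2(\mathbb F_3)$ that is not contained in $\mathrm{SL}_2(\mathbb F_3)$. The only such subgroup is the whole group. Thus $G_{L(\zeta_3)}$ has image $\mathrm{SL}_2(\mathbb F_3)$, which is absolutely irreducible.

By (Q6), $E$ is modular over every totally real field. Take for $\pi_0$ the form attached to $E/L$. ∎

*Proof of Theorem A.* Suppose first that $\pi$ has CM. It is then induced from a Hecke character $\chi$ of a totally imaginary quadratic extension $M/F$. The automorphic induction of $\chi\circ N_{MF'/M}$ to $F'$ has the required parameters. It is cuspidal because its archimedean parameters are irreducible.

Now suppose that $\pi$ has no CM. Let $d$ be the degree of the Galois closure of $F'/F$. By (Q1), we can choose $\ell\geq7$ and $\iota$ such that, writing $\rho=\rho_{\pi,\iota}$:

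* $\bar\rho$ is $d$-big;
* $F$ and $\pi$ are unramified above $\ell$;
* the Hodge–Tate weights of $\rho$ differ by at most $\ell-2$.

In particular, $\rho$ is potentially diagonalizable above $\ell$.

**A solvable extension.** There is a totally real solvable Galois extension $L/F$ such that:

1. $\bar\rho|_{G_L}$ is unramified at all finite places not above $2\ell$, and is trivial on the decomposition groups above $2\ell$;
2. $\det\bar\rho=\bar\varepsilon$ on $G_L$;
3. $[L:\mathbb Q]$ and the number of places of $L$ above 2 are both even.

Indeed, (Q7) gives (1). For (2), adjoin the cyclic extension cut out by $\bar\varepsilon^{-1}\det\bar\rho$, which is totally real because $\rho$ is totally odd. For (3), adjoin $\sqrt m$ for a positive integer $m\equiv1\pmod 8$ that is not yet a square in the field.

Put $L'=LF'$, a totally real solvable Galois extension of $F'$. By Lemma 2.1, $\bar\rho$ is big on $G_{F'}$, hence on $G_{L'}$, and hence on $G_L$. By (Q2), $\rho|_{G_L}$ is modular.

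**Passing to weight two.** By (1) and (2), $L_v$ contains $\zeta_\ell$ for each $v\mid2\ell$. At these places we choose lifts of the trivial representation $\bar\rho|_{G_v}$ as follows.

* For $v\mid\ell$, take $\varepsilon\oplus1$.
* For $v\mid2$, take the $\ell$-adic Tate module of the Tate curve whose parameter is the $\ell$-th power of a uniformizer.

By (Q3)(b), there is $\pi_1\in\mathcal H(L)$ that is Steinberg above 2, is unramified above $\ell$, and satisfies $\bar\rho_{\pi_1,\iota}\simeq\bar\rho|_{G_L}$.

**Conclusion.** Apply Proposition 5.4 to the extension $L'/L$, the form $\pi_1$ and the seed $\pi_0$ of Lemma 6.1. It shows that $\rho_{\pi_1,\iota}|_{G_{L'}}$ is modular.

This representation is Barsotti–Tate above $\ell$, hence potentially diagonalizable. It has the same big reduction as $\rho|_{G_{L'}}$. So $\rho|_{G_{L'}}$ is modular by (Q5). Finally, (Q2) applied to $L'/F'$ shows that $\rho|_{G_{F'}}$ is modular. ∎

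*Proof of Corollary B.* (1) Apply Theorem A to the maximal totally real subfield of the CM field, which contains $F$. Then apply quadratic base change [La].

(2) The base change $\Pi$ has no CM, by (Q1) and Lemma 2.1. By Newton and Thorne [NT], all symmetric powers of a Hilbert form without CM exist and are cuspidal. Comparing local parameters shows that $\mathrm{Sym}^n\Pi$ is the base change of $\mathrm{Sym}^n\pi$.

(3) Curves with CM are modular, so assume $j(E)\neq0,1728$. Then $E$ is a quadratic twist of the base extension of a curve $E_0$ over the totally real field $\mathbb Q(j(E))$. All elliptic curves over the fields listed are modular [BCDT, FLS, DNS, Bo]. Apply Theorem A to the form attached to $E_0$, and twist. ∎
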